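\documentclass[12pt]{amsart}

\usepackage{amssymb,times}
\usepackage{hyperref}
\usepackage{microtype}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title[A short proof of the broken book theorem]{A short proof of the broken book theorem, with no broken binding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{open book decomposition, broken book decomposition, Birkhoff section, Reeb vector field, pseudo-holomorphic curve}

\begin{abstract}
Colin, Dehornoy and Rechtman proved that on a closed $3$-manifold every Reeb vector field close to a nondegenerate one is carried by a broken book decomposition. We give a short proof, in which the broken part of the binding turns out to be empty. In particular every nondegenerate Reeb vector field in dimension $3$ has a Birkhoff section.
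\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By a theorem of Giroux, a contact structure on a closed $3$-manifold always has a Reeb vector field that is transverse to the pages of an open book~\cite{Gi}.
If the Reeb vector field is prescribed in advance, such a decomposition is much harder to find.
Colin, Dehornoy and Rechtman obtained one by relaxing the local model at the binding, in the spirit of the finite energy foliations of Hofer, Wysocki and Zehnder~\cite{HWZ3}.
Their result is the following (see Section~\ref{sec-def} for the definitions).

\begin{thm}[{\cite[Theorem~1.1]{CDR}}]\label{thm: CDR}
Let $M$ be a closed $3$-manifold. The nondegenerate Reeb vector fields on $M$ are contained in a $C^1$-open set of Reeb vector fields, each of which is $\partial$-strongly carried by a broken book decomposition.
\end{thm}

The binding of a broken book has {\it radial} components, around which the pages turn as in an open book, and {\it broken} components, which account for much of the length of the proof in~\cite{CDR}.
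We prove Theorem~\ref{thm: CDR} by showing that broken components are never needed.

\begin{thm}\label{thm: main}
Let $R$ be a nondegenerate Reeb vector field on a closed $3$-manifold. Every smooth vector field that is sufficiently $C^1$-close to $R$, Reeb or not, is $\partial$-strongly carried by a rational open book decomposition.
\end{thm}

A rational open book is a broken book whose binding is entirely radial. So Theorem~\ref{thm: CDR} follows by taking the union of these neighborhoods over all~$R$.

\medskip

The proof starts, like the one in~\cite{CDR}, from pseudo-holomorphic curves in $\R\times M$ passing through prescribed points. It then rests on two observations.

The first is that {\it every} point $z\in M$ lies on the projection of a nontrivial curve of bounded action.
The difficulty is at points of short periodic orbits, where the trivial cylinder over the orbit already satisfies the point constraint. This is how broken components arise in~\cite{CDR}.
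We impose $N$ points instead of one, place them on a holomorphic disc transverse to the cylinder, and let them collide.
The cylinder could absorb them only by appearing in the limit with multiplicity at least $N$. This costs an action linear in~$N$, whereas an action $o(N)$ suffices to pass through $N$ points.

The second is that the projected curves need not be made embedded or disjoint.
Spreading one of them along the flow gives a closed $1$-form that is nonnegative on $R$, and forms can be added.
A finite sum is positive on $R$ everywhere, and its kernel is, after a small adjustment, the open book.

Compared with~\cite{CDR}, we thus dispense with the resolution of double and triple points, the partition conditions, the study of limit buildings in the sectors of a hyperbolic orbit, and the sutured decomposition with its local models.
The passage to a $C^1$-neighborhood becomes elementary and uses no cobordism maps.
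In exchange we quote a quantitative form of the existence of curves: the nonvanishing of the $U$-map is replaced by the sublinear growth of Hutchings' elementary spectral invariants~\cite{Hu2}.
Both facts come from Seiberg--Witten theory. Some deep input is to be expected, since Theorem~\ref{thm: CDR} implies the Weinstein conjecture for nondegenerate forms.
The results on curves that we use are stated in Section~\ref{ssec-curves}, and none of them depends on~\cite{CDR}.

\medskip

The pages given by Theorem~\ref{thm: main} are Birkhoff sections, so the theorem also proves the nondegenerate case of the conjecture, made in~\cite{CDR}, that every Reeb vector field has one.
This was known when stable and unstable manifolds intersect transversally, by Contreras and Mazzucchelli~\cite{CM}, and when the Liouville measure is a limit of periodic orbits, by Colin, Dehornoy, Hryniewicz and Rechtman~\cite{CDHR}.
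Both proofs start from Theorem~\ref{thm: CDR}. We know of no earlier proof without such a hypothesis.

Several of the ideas below are borrowed.
The plan of covering $M$ by projected curves and summing them is that of~\cite{CDR}, and sums of transverse surfaces go back to Fried~\cite{Fr2}.
The description of sections by closed forms is due to Schwartzman~\cite{Sc}, Sullivan~\cite{Su} and Fried~\cite{Fr1}.
Section~\ref{ssec-book} is an elementary case of the version with boundary found in~\cite{Hr,CDHR}, and openness of $\partial$-strong Birkhoff sections among Reeb flows is proved in~\cite{CDHR}.
Sublinear growth of spectral invariants is a familiar tool in Reeb dynamics, see~\cite{CGH,Hu3}, and colliding point constraints are close in spirit to the tangency constraints of~\cite{MS}.
What we believe to be new is their use in Proposition~\ref{prop: crossing}.

\medskip

Section~\ref{sec-def} fixes the definitions. In Section~\ref{sec-construction} we construct the open book for a nondegenerate Reeb vector field, and in Section~\ref{sec-open} we show that it survives $C^1$-small perturbations.

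\section{Sections, open books and broken books}\label{sec-def}

Throughout, $M$ is a closed $3$-manifold, which we may assume connected, and $\lambda$ is a contact form on $M$.
Its Reeb vector field $R$ is defined by $\lambda(R)=1$ and $i_Rd\lambda=0$, and has flow $\phi^t$.
We assume that $R$ is {\it nondegenerate}: no linearized return map of a periodic orbit has a root of unity as an eigenvalue.
Then only finitely many periodic orbits have period below a given bound.

\subsection{Blow-ups and sections}

Let $X$ be a smooth nonvanishing vector field on $M$ and $K$ a finite union of periodic orbits of $X$.
The {\it blow-up} $M_K$ is the compact manifold obtained by replacing each component $k$ of $K$ with the torus $\Sigma_k$ of its normal directions. We write $p:M_K\to M$ for the projection.
If $(\tau,\zeta)$ are tubular coordinates with $k=\{\zeta=0\}$ and $\zeta=re^{i\theta}$, then $(\tau,\theta,r)$ are coordinates on $M_K$ in which $\Sigma_k=\{r=0\}$.
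The vector field lifts to a smooth vector field on $M_K$, tangent to the boundary and still denoted by $X$. On $\Sigma_k$ it generates the linearized flow.

\begin{defn}
An {\it $X$-section} is a compact immersed surface whose boundary covers periodic orbits of $X$ and whose interior is embedded and transverse to $X$.
It is {\it $\partial$-strong} if, for each boundary orbit $k$, it extends to $\Sigma_k$ along embedded curves transverse to $X$.
It is a {\it Birkhoff section} if every orbit meets it in bounded time.
\end{defn}

\subsection{Open books and broken books}

\begin{defn}
A {\it broken book decomposition} consists of a link $K$, the {\it binding}, and a cooriented foliation $\F$ of $M\setminus K$ whose leaves are properly embedded and compactify to smooth compact surfaces with boundary in $K$, the {\it pages}.
Each component $k$ of $K$ is of one of two types.
Either it is {\it radial}: a neighborhood of $k$ is foliated by annuli having one boundary circle on $k$.
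Or it is {\it broken}: on a transverse disc, $\F$ has four radial sectors alternating with four sectors foliated by hyperbolas.

The decomposition is a {\it rational open book} if $\F$ comes from a fibration of $M\setminus K$ over the circle and its leaves are $\{\theta=\mathrm{const}\}$ in local cylindrical coordinates along $K$. All binding components are then radial.
\end{defn}

\begin{defn}
A vector field $X$ is {\it $\partial$-strongly carried} by $(K,\F)$ if it is tangent to $K$, it is positively transverse to $\F$, and all the pages are $\partial$-strong $X$-sections.
\end{defn}

These are the notions of~\cite[Section~2]{CDR}. As there, no relation is required between the direction of $X$ along $K$ and the boundary orientation of the pages.

\section{Construction of the open book}\label{sec-construction}

We first find a nontrivial curve through every point (Proposition~\ref{prop: crossing}), then turn each curve into a closed $1$-form (Proposition~\ref{prop: form}), and finally turn the sum of these forms into an open book (Proposition~\ref{prop: book}).

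\subsection{Three facts on pseudo-holomorphic curves}\label{ssec-curves}

Let $s$ be the first coordinate on $\R\times M$.
An almost complex structure $J$ on $\R\times M$ is {\it compatible} if it is invariant under translation in $s$, sends $\partial_s$ to $R$, and restricts on $\xi=\ker\lambda$ to a complex structure compatible with $d\lambda$.
A {\it curve} is a $J$-holomorphic map $u:F\to\R\times M$, where $F$ is a closed Riemann surface, possibly disconnected, with finitely many punctures.
We require that $u$ be nonconstant on each component and asymptotic at each puncture to a possibly multiply covered periodic orbit, with $s\to+\infty$ (a positive end) or $s\to-\infty$ (a negative end). In particular $u$ is proper.

The {\it action} $\A(u)$ is the sum of the periods of the positive ends.
By Stokes' theorem, every end has period at most $\A(u)$.
A connected curve is {\it trivial} if its image is the cylinder $\R\times k$ over a periodic orbit~$k$.

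The first fact is the existence of curves.

\begin{thm}[Hutchings~\cite{Hu2}]\label{thm: existence}
There are real numbers $c_N$, depending only on $(M,\lambda)$ and satisfying $c_N/N\to0$, with the following property.
For every compatible $J$, any $N$ distinct points of $\R\times M$ lie on a curve of action at most $c_N$.
\end{thm}

Here $c_N$ is the $N$-th elementary spectral invariant~\cite[Sections~3 and~4]{Hu2}.
It is defined as the supremum, over $N$-tuples of points and over a class of almost complex structures, of the least action of a curve through the points.
Up to reparametrizing $s$, that class contains all compatible structures.
By \cite[Theorem~1.19]{Hu2}, which rests on~\cite{CGHR}, one has $c_N^2/N\to2\int_M\lambda\wedge d\lambda$.

The second fact is Taubes' compactness theorem for currents~\cite{Ta}, in the form given in \cite[Section~5.3, Lemma~5.11 and its proof]{Hu1}; see also \cite[Section~6.4]{HT}. It requires no bound on the genus.

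\begin{thm}\label{thm: compactness}
Fix a compatible $J$. A sequence of curves of action at most $L$ has a subsequence converging on compact sets, both as currents and as point sets, to a finite sum $\sum m_iC_i$.
The $C_i$ are distinct, connected, somewhere injective curves, the $m_i$ are positive integers, and $\sum m_i\A(C_i)\le L$.
\end{thm}

The third fact, due to Hofer, Wysocki and Zehnder~\cite{HWZ1,HWZ2}, describes the projection of a curve to $M$. For the asymptotic formula in the form below, see \cite[Theorem~2.2]{Si}.

\begin{thm}\label{thm: shape}
Let $u$ be a nontrivial connected curve and $v:F\to M$ its projection.
\begin{enumerate}
\item Away from finitely many points, $v$ is an immersion transverse to $R$.
\item Consider an end covering $m$ times a simple orbit $k$ of period $T_k$.
There are tubular coordinates $(\tau,\zeta)\in\R/T_k\Z\times\C$, with $R=\partial_\tau$ along $k$, and a parametrization of the end by $(s,t)\in[s_0,\infty)\times\R/mT_k\Z$, such that
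\[ v(s,t)=\big(t,\ e^{-|\nu|s}(h(t)+\varepsilon(s,t))\big). \]
Here $\nu$ is a nonzero real number, $\varepsilon$ and its derivatives tend uniformly to $0$ as $s\to\infty$, and $h$ is a nowhere vanishing solution of
\begin{equation}\label{eq: eigen}
\dot h-B(t)h=i\nu h,
\end{equation}
where $\dot\zeta=B(\tau)\zeta$ is the linearized flow along $k$.
\end{enumerate}
\end{thm}

\subsection{A nontrivial curve through every point}\label{ssec-crossing}

Let $T>0$ be a lower bound for the periods of $R$. By Theorem~\ref{thm: existence} we can fix $N$ such that
\begin{equation}\label{eq: N}
c_N<NT .
\end{equation}
From now on, $K$ is the link formed by all periodic orbits of period at most~$c_N$.

\begin{prop}\label{prop: crossing}
For every $z\in M$ there are a compatible $J$ and a nontrivial connected curve through $(0,z)$ with all its ends on $K$.
\end{prop}

\begin{proof}
Take Darboux coordinates $(\tau,\zeta)$ centered at $z$, with $\zeta=x+iy$ and $\lambda=d\tau+\frac12(x\,dy-y\,dx)$.
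Choose a compatible $J$ for which $d\zeta|_\xi$ is complex linear near $z$, and set $w=s-\frac14|\zeta|^2+i\tau$.
The forms $d\zeta$ and $ds+i\lambda$ are complex linear, hence so is
\[ dw=ds+i\lambda-\tfrac12\bar\zeta\,d\zeta . \]
Thus $(w,\zeta)$ are holomorphic coordinates centered at $(0,z)$. The axis $\{\zeta=0\}$ lies over the orbit of $z$.

For large $n$, Theorem~\ref{thm: existence} gives a curve $u_n$ of action at most $c_N$ through the $N$ points
\[ (w,\zeta)=(0,j/n),\qquad j=1,\dots,N. \]
By Theorem~\ref{thm: compactness} we may assume that $u_n$ converges to $C=\sum m_iC_i$.
This limit contains $(0,z)$, and every $C_i$ has its ends on $K$.
It remains to see that one of the $C_i$ through $(0,z)$ is nontrivial.

Suppose not. Then $z$ lies on a periodic orbit $k$, and $\R\times k$ is the only $C_i$ through $(0,z)$.
Its multiplicity $m$ satisfies $mT\le c_N$, so $m<N$ by~\eqref{eq: N}.
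Choose $\delta>0$ so small that $C$ equals $m\,\{\zeta=0\}$ near the closure of the bidisc $P=\{|w|<\delta,\ |\zeta|<\delta\}$.
By convergence of point sets, for large $n$ the part of $u_n$ in $\overline P$ lies in $\{|\zeta|<\delta/2\}$. Therefore
\[ w\circ u_n:\ u_n^{-1}(P)\longrightarrow\{|w|<\delta\} \]
is a proper holomorphic map.
Its domain has no compact component, because $u_n$ is nowhere locally constant. So it is a branched covering, of some degree $d_n$.
Its fiber over $0$ has at least $N$ points, whence $d_n\ge N$.

On the other hand, $d_n$ is the integral over $u_n$ of the test form $\beta(\zeta)\,w^*\omega$.
Here $\omega$ is a compactly supported $2$-form of integral $1$ on $\{|w|<\delta\}$, and $\beta$ is supported in $\{|\zeta|<\delta\}$ and equals $1$ on $\{|\zeta|\le\delta/2\}$.
Convergence of currents gives $d_n\to m<N$, a contradiction.
\end{proof}

\subsection{From curves to closed forms}\label{ssec-forms}

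Let $\Psi$ be a local diffeomorphism and $\alpha$ a $1$-form on its domain, such that $\Psi$ is proper on the support of $\alpha$.
We write $\Psi_*\alpha$ for the form whose value at $y$ is the sum of $\alpha_x\circ(d_x\Psi)^{-1}$ over $x\in\Psi^{-1}(y)$.
It is smooth, and it is closed if $\alpha$ is.

\begin{prop}\label{prop: form}
For every $z\in M$ there is a smooth closed $1$-form $\eta_z$ on $M_K$ such that $\eta_z(R)\ge0$ everywhere and $\eta_z(R)>0$ on $p^{-1}(z)$.
\end{prop}

\begin{proof}
Let $v:F\to M$ be the projection of the curve given by Proposition~\ref{prop: crossing}.
Let $Q\subset F$ be the finite set consisting of one preimage of $z$ and the exceptional points of Theorem~\ref{thm: shape}(1).
We first adjust $v$ at the ends and near~$Q$.

\smallskip
\noindent{\it Step 1: straightening the ends.}
Use the coordinates of Theorem~\ref{thm: shape}(2) and the frame $(\partial_\tau,\partial_\theta,r\partial_r)$. By~\eqref{eq: eigen}, as $s\to\infty$ we have, uniformly in $t$,
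\[ \partial_sv\to(0,0,-|\nu|),\quad \partial_tv-R\to(0,\nu,0),\quad R\to\big(1,\operatorname{Im}\tfrac{Bh}{h},\operatorname{Re}\tfrac{Bh}{h}\big). \]
These three limits are linearly independent, and the computation only uses that $\varepsilon$ is $C^1$-small.
So $v$ remains an immersion transverse to $R$ on the end if we cut $\varepsilon$ off to zero over an interval $s_1\le s\le s_1+1$, with $s_1$ large.
Further out, the end is now
\[ (\tau,\theta,r)=\big(t,\ \arg h(t),\ \varrho\,|h(t)|\big),\qquad \varrho=e^{-|\nu|s}. \]
Add the circle $\{\varrho=0\}$ at each end, so that $F$ becomes the interior of a compact surface $\overline F$.
On a collar of $\partial\overline F$, the map $v$ is a smooth immersion into $M_K$, transverse to $\partial M_K$. It is also transverse to $R$ up to the boundary, because $\nu\ne0$.

\smallskip
\noindent{\it Step 2: flattening near $Q$.}
For $q\in Q$, take a flow box $D_q\times(-\epsilon,\epsilon)$ centered at $v(q)$.
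Multiply the second component of $v$ by a cut-off function that vanishes near $q$.
This changes neither $v(q)$ nor the first component, so $v$ is still an immersion transverse to $R$ outside $Q$.
It now maps a disc $V_q$ around $q$, containing no other point of $Q$, into the transverse disc $D_q$.

\smallskip
\noindent{\it Step 3: spreading along the flow.}
Fix a smooth function $\rho\ge0$ supported in $[-1,1]$, with $\rho(0)>0$. The map
\[ \Phi:F\times\R\to M,\qquad \Phi(x,t)=\phi^t(v(x)) \]
sends $\partial_t$ to $R$ and is a local diffeomorphism outside $Q\times\R$.
Its restriction to $F\times[-1,1]$ is proper over $M\setminus K$. Hence
\[ \eta_z=\Phi_*\big(\rho(t)\,dt\big) \]
is a closed form on the dense open set $M\setminus\big(K\cup\Phi(Q\times[-1,1])\big)$, and $\eta_z(R)\ge0$ there.
It suffices to show that $\eta_z$ extends smoothly to $M_K$ with $\eta_z(R)>0$ on $p^{-1}(z)$; the other two properties then hold by continuity.

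A partition of unity on $\overline F$ writes $\eta_z$ as a finite sum of terms $\Phi_*(\beta\rho\,dt)$, each nonnegative on $R$, where $\beta\geq 0$ is of one of three kinds.

If $\beta$ has compact support in $F\setminus Q$, the term is smooth on $M$, and we pull it back by $p$.

If $\beta$ is supported in the collar of $\partial\overline F$, the term is smooth on $M_K$. Indeed, by Step~1, $\Phi$ is there a local diffeomorphism to $M_K$ up to the boundary.

Finally, suppose that $\beta$ is supported in $V_q$ and equals $1$ near $q$. The term is then $\Psi_*(b\rho\,dt)$, where $\Psi:D_q\times\R\to M$ is the local diffeomorphism $(y,t)\mapsto\phi^t(y)$ and
\[ b(y)=\sum_{x\in V_q,\ v(x)=y}\beta(x),\qquad y\in D_q\setminus\{v(q)\}. \]
We claim that $b$ extends smoothly to $v(q)$, with a positive value.
The map $v:V_q\setminus\{q\}\to D_q$ is a local diffeomorphism, so its fibers are countable and its Jacobian has constant sign.
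We can thus choose a closed disc $V'$ around $q$ on which $\beta=1$ and such that $v(q)\notin v(\partial V')$.
For $y\neq v(q)$ close to $v(q)$, the number of preimages of $y$ in $V'$ is the absolute value of the winding number of $v(\partial V')$ around $v(q)$.
This is a constant, and it is positive since some such $y$ has a preimage.
The preimages outside $V'$ contribute a function that is smooth and nonnegative near $v(q)$. This proves the claim.

So the term is smooth on $M$ and positive on $R$ at $v(q)$, and again we pull it back by $p$. As $z\in v(Q)$, the proof is complete.
\end{proof}

\begin{cor}\label{cor: positive}
There is a closed $1$-form $\eta$ on $M_K$ with $\eta(R)>0$ everywhere.
\end{cor}

\begin{proof}
The open sets $\{\eta_z(R)>0\}$ cover the compact manifold $M_K$. Add the forms of a finite subcover.
\end{proof}

\subsection{From closed forms to open books}\label{ssec-book}

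\begin{prop}\label{prop: book}
There are a sublink $K'\subset K$ and a fibration $f:M_{K'}\to\R/\Z$ with $df(R)>0$ everywhere, whose fibers project to the pages of a rational open book with binding $K'$.
This open book $\partial$-strongly carries~$R$.
\end{prop}

\begin{proof}
Take $\eta$ from Corollary~\ref{cor: positive}. The inequality $\eta(R)>0$ is an open condition.
So, as in Tischler's argument~\cite{Ti}, we can add a small closed form and rescale to arrange that the group of periods of $\eta$ is $\Z$.
We now put $\eta$ in normal form near each component $k$ of $K$.

By Floquet theory there are tubular coordinates $(\tau,\zeta)$, with $R=\partial_\tau$ along~$k$, in which the linearized flow is $\dot\zeta=B\zeta$ for a constant traceless matrix $B$.
(If $k$ is negative hyperbolic, $\zeta$ is defined only up to sign, but $d\theta$ is still well defined.)
On a collar of $\Sigma_k$ we can write
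\[ \eta=\sigma+dg,\qquad \sigma=a\,d\theta+b\,d\tau, \]
with $a$ and $b$ constant. Replacing $\zeta$ by its image under a constant matrix of $SL_2(\R)$ conjugates $B$ and does not affect $a$ or $b$.

We claim that $B$ can be chosen so that $\sigma(R)=a\dot\theta+b$ is positive on~$\Sigma_k$.
Along any orbit in $\Sigma_k$, the functions $\sigma(R)$ and $\eta(R)$ have the same time average, which is therefore positive.
If $k$ is elliptic, take for $B$ an infinitesimal rotation. Then $\sigma(R)$ is constant, hence positive.
If $k$ is hyperbolic, take
\[ B=\begin{pmatrix}\kappa&-\Lambda\\0&-\kappa\end{pmatrix},\qquad\text{so that}\qquad \dot\theta=\Lambda\sin^2\theta-2\kappa\sin\theta\cos\theta, \]
where $\Lambda\in\R$ is at our disposal.
The orbit $\theta=0$ shows that $b>0$, which settles the case $a=0$.
If $a\neq0$ and $a\Lambda>0$, completing the square gives $a\dot\theta\ge-a\kappa^2/\Lambda$. This exceeds $-b$ when $|\Lambda|$ is large, and the claim follows.

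Fix a closed collar $\{r\le r_0\}$ on which $\sigma(R)>0$. Since $R$ is tangent to~$\Sigma_k$, we have $dr(R)=O(r)$.
For any $\epsilon>0$ there is a cut-off function $\beta(r)\in[0,1]$, equal to $1$ near $0$ and supported in $[0,r_0)$, with $|r\beta'|\le\epsilon$.
The value of $\eta-d(\beta g)$ on $R$ is
\[ (1-\beta)\,\eta(R)+\beta\,\sigma(R)-g\,\beta'\,dr(R), \]
which is positive for small $\epsilon$.
Replacing $\eta$ by this form, we may assume that $\eta=a\,d\theta+b\,d\tau$ near $\Sigma_k$, for every $k$.

If $a=0$, then $\eta=b\,d\tau$ extends smoothly across $k$ in $M$, and is positive on $R$ there. We remove such components from $K$ and call $K'$ the remaining link.
On $M_{K'}$ we have $\eta=df$ for a map $f:M_{K'}\to\R/\Z$.
As $df(R)>0$ and $R$ is tangent to the boundary, both $f$ and its restriction to the boundary are submersions.
So $f$ is a fibration with compact fibers, which are connected because the periods of $\eta$ generate $\Z$.

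Near a component $k$ of $K'$, the fibers are the helicoids
\[ \theta+(b/a)\tau=\mathrm{const}. \]
They project to smooth annuli, immersed up to the boundary, each with one boundary circle covering $k$. They are radial in the local cylindrical coordinates $(r,\theta+(b/a)\tau,\tau)$.
We have thus obtained a rational open book, with pages positively transverse to $R$.
The trace of a page on $\Sigma_k$ is a fiber of $f|_{\Sigma_k}$, so it is embedded and transverse to $R$. Hence the pages are $\partial$-strong.
\end{proof}

Every orbit in $M_{K'}$, including those in the boundary, meets every fiber of $f$ within time $1/\min df(R)$. So the pages are Birkhoff sections.

\section{Openness}\label{sec-open}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $K'$ and $f$ be given by Proposition~\ref{prop: book}, and let $X$ be a smooth vector field that is $C^1$-close to $R$.

Each component $k$ of $K'$ is nondegenerate, so it continues to a nearby periodic orbit of $X$.
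In tubular coordinates this orbit is a graph $\zeta=c(\tau)$, where $c$ is $C^0$-small and solves $\dot c=W_X(\tau,c)$, with $W_X=d\zeta(X)/d\tau(X)$.
The function $W_X$ is $C^1$-close to $W_R$, which vanishes on $\{\zeta=0\}$. The equation and its derivative then show that $c$ is $C^2$-small.
For a fixed cut-off function $\beta$ with $\beta(0)=1$, the formula
\[ \psi(\tau,\zeta)=\big(\tau,\ \zeta+\beta(\zeta)c(\tau)\big), \]
applied near each $k$, defines a diffeomorphism $\psi$ of $M$ that is $C^2$-close to the identity.
The vector field $Y=\psi^*X$ is $C^1$-close to $R$ and tangent to~$K'$.

The $\zeta$-component of $Y-R$ vanishes on $K'$, so it is bounded by a constant times $r\,\|Y-R\|_{C^1}$.
Hence $d\theta(Y-R)$ is uniformly small, and the lifts of $Y$ and $R$ to $M_{K'}$ are $C^0$-close.
Therefore $df(Y)>0$ on all of $M_{K'}$, boundary included.
As in the proof of Proposition~\ref{prop: book}, this means that the open book defined by $f$ $\partial$-strongly carries $Y$.
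Its image under $\psi$ $\partial$-strongly carries $X$.
\end{proof}

\end{document}
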